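\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{THEOREM}{Theorem}[section]
\newtheorem{LEMMA}[THEOREM]{Lemma}
\newtheorem{PROP}[THEOREM]{Proposition}
\theoremstyle{remark}
\newtheorem{REMARK}[THEOREM]{Remark}

\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^2}
\def\p{\partial}
\def\n{\nabla}
\def\e{\varepsilon}
\def\w{\omega}
\def\brho{\bar\rho}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cG{\mathcal G}
\def\cJ{\mathcal J}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cS{\mathcal S}
\def\sT{\mathsf T}\def\sU{\mathsf U}\def\sH{\mathsf H}\def\sR{\mathsf R}
\def\se{\mathsf e}\def\sn{\mathsf n}
\def\tot{\mathrm{tot}}\def\tg{\mathrm{tan}}
\def\tP{\widetilde P}\def\tQ{\widetilde Q}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Div}{Div}
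\DeclareMathOperator{\Grad}{Grad}
\DeclareMathOperator{\re}{Re}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Stability of piston-driven shocks]{Stability of Self-Similar Shocks Driven by\\ a Non-Spherical Expanding Piston}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the full three-dimensional Euler equations outside a piston that grows from a point into a gas at rest. For a sphere expanding at constant speed, Taylor found a self-similar flow bounded by a spherical shock. We prove that this flow is nonlinearly stable under small analytic perturbations of the shape and motion of the piston, with no symmetry assumption, whenever the piston speed is at most half the ambient sound speed. The perturbed flow carries vorticity and variable entropy. It exists for all time, contains a single shock, and converges to Taylor's flow at an algebraic rate, apart from an entropy layer on the piston. Expansion acts as damping in similarity variables, as in the work of Jang and Leslie on expanding elastic bodies. The main new ingredients are a flux identity that separates sound from vorticity uniformly in all frequencies, and an analytic energy estimate that tolerates the entropy layer.
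\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An ideal gas in the exterior of a moving impermeable body $\mathcal P(t)\subset\R^3$, the \emph{piston}, is governed by the system
\begin{equation}\label{e:Euler}
\begin{cases}
\p_t\rho+\Div(\rho u)=0,\\
\p_t(\rho u)+\Div(\rho u\otimes u)+\Grad p=0,\\
\p_t\big(\frac12\rho|u|^2+\frac{p}{\gamma-1}\big)+\Div\big((\frac12\rho|u|^2+\frac{\gamma p}{\gamma-1})u\big)=0,\\
u\cdot\mathbf n=\text{normal speed of }\p\mathcal P(t)\quad\text{on }\p\mathcal P(t).
\end{cases}
\end{equation}
Here $\rho$, $u$, and $p$ are the density, velocity, and pressure, and $1<\gamma\le2$. At $t=0$ the piston is a single point and the gas is in a constant state $(\rho_0,0,p_0)$, with sound speed $c_0=(\gamma p_0/\rho_0)^{1/2}>0$. We use polar coordinates $(r,\w)$. The symbols $\Grad$ and $\Div$ refer to $\R^3$, while $\n$ and $\diver$ refer to $\Sp$.

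When $\mathcal P(t)$ is a ball of radius $bt$, Taylor \cite{Taylor} found a self-similar solution in which a spherical shock runs ahead of the piston. We ask whether this picture persists for all time when the piston is neither spherical nor in uniform motion. The global results known to us assume either symmetry or potential flow. Without these assumptions the shock generates vorticity and entropy. Both act back on the shock by emitting sound, and both are swept into an ever thinner layer on the piston.

We first describe Taylor's flow, then derive the equations for a perturbation and define the norms in which it is measured. The theorem and a discussion of earlier work conclude the Introduction.

\subsection{Dynamics and the background flow}

\subsubsection{Jump conditions and similarity variables}
Behind a shock with unit normal $\mathbf n$ and normal speed $D>c_0$, the velocity is $\sU(D)\mathbf n$, where $\sU(D)=\frac{2(D^2-c_0^2)}{(\gamma+1)D}$, and
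\begin{equation}\label{e:RH}
\rho(D-\sU)=\rho_0D,\qquad p=p_0+\rho_0D\sU,\qquad
\frac{\gamma p}{(\gamma-1)\rho}+\frac{(D-\sU)^2}2=\frac{c_0^2}{\gamma-1}+\frac{D^2}2.
\end{equation}
We choose units in which the unperturbed shock has speed $1$, so that $c_0<1$. Let $\rho_*(p)=\mathrm{const}\cdot p^{1/\gamma}$ be the isentrope through the state behind that shock, and put
\[
H=\frac{\gamma p}{(\gamma-1)\rho_*(p)},\qquad a=\frac{\rho_*(p)}{\rho}.
\]
Thus $a$ is a function of the entropy and $aH$ is the enthalpy. The values $\sH(D)$ and $\mathsf a(D)$ of these quantities behind a shock are analytic near $D=1$, and $\mathsf a(1)=1$.

Let $s=\log t$ and $\xi=r/t$. With $\Grad$ and $\Div$ now taken in the variable $\xi\w$, smooth solutions satisfy
\begin{equation}\label{e:ss}
\sT H+(\gamma-1)H\Div u=0,\qquad \sT u+a\Grad H=0,\qquad \sT a=0,
\end{equation}
where $\sT=\p_s+(u-\xi\w)\cdot\Grad$.

\subsubsection{Taylor's flow}
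This is the steady solution $u=U(\xi)\w$, $H=h(\xi)$, $a=1$ of \eqref{e:ss} on $b\le\xi\le1$. In terms of $m=\xi-U$ and $c^2=(\gamma-1)h$, it satisfies
\begin{equation}\label{e:Taylor}
h'=mU',\qquad U'=-\frac{2Uc^2}{\xi(c^2-m^2)},\qquad 0\le m<c,
\end{equation}
with $U(b)=b$, $U(1)=\sU(1)$, and $h(1)=\sH(1)$. Such a flow exists for every piston speed; see \cite{Taylor,CF,Chen,Viscous}. We denote its density and pressure by $\brho$ and $\bar p$. Since \eqref{e:Taylor} is regular at both ends, the profiles extend analytically to a neighborhood of $[b,1]$. We set
\[
U_1=U(1),\qquad \kappa=m(1)=1-U_1=\rho_0/\brho(1),\qquad A=\mathsf a'(1),\qquad w=\xi^2\brho .
\]

\subsection{Equations and norm hierarchies for the perturbation}

\subsubsection{Equations of motion}
Let the piston be $\{r\le t(b+\eta(s,\w))\}$, with $\eta$ given, and let the shock be $\{r=t(1+X(s,\w))\}$, with $X$ unknown. We flatten both surfaces by writing
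\[
\xi=x+\eta+\frac{x-b}{1-b}(X-\eta),\qquad b\le x\le1 .
\]
Background functions are evaluated at $x$ unless another argument is shown. The unknown $f=(q,v,Z,\vartheta)$, with $Z$ tangent to $\Sp$, is defined by
\begin{gather*}
H=h(\xi)+q,\qquad u=(U(\xi)+z_r)\w+Z,\qquad a=1+\theta,\qquad \vartheta=m\theta,\\
z_r=v+m(b+\eta)+\eta_s+\xi^{-1}Z\cdot\n\eta .
\end{gather*}
In the coordinates $(s,x,\w)$ we have
\begin{equation}\label{e:T}
\sT=\cD+\frac{Z\cdot\n}{\xi}+\frac{\varpi}{\xi_x}\,m\p_x,\qquad \cD=\p_s-m\p_x,
\end{equation}
where
\[
m\varpi=v+m(b+\eta)-m(\xi)+m\xi_x-\frac{x-b}{1-b}\Big(\p_s+\frac{Z\cdot\n}\xi\Big)(X-\eta).
\]
The function $m$ has a simple zero at $x=b$. Hence $\varpi-v/m$ is analytic in $x$, $Z$, $X$, $\eta$, and the first derivatives of $X$ and $\eta$, and it vanishes when $X=\eta=0$. Writing $z=z_r\w+Z$ and letting $\n$ act covariantly on $Z$, we obtain from \eqref{e:ss}
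\begin{equation}\label{e:pert}
\begin{aligned}
&\sT q+h'(\xi)z_r+(\gamma-1)\big(U'(\xi)+2U(\xi)/\xi\big)q+\big(c^2(\xi)+(\gamma-1)q\big)\Div z=0,\\
&\sT z_r-|Z|^2/\xi+U'(\xi)z_r+a\,q_x/\xi_x+\theta h'(\xi)=0,\\
&\xi\,\sT Z+(U(\xi)+z_r)Z+a(\n q-q_x\n\xi/\xi_x)=0,\qquad\qquad \sT\theta=0,
\end{aligned}
\end{equation}
in which
\begin{equation}\label{e:div}
\Div z=\frac{v_x}{\xi_x}+\frac{2z_r+\diver Z}{\xi}-\frac{Z\cdot\n\eta}{\xi^2}-\frac{x-b}{1-b}\cdot\frac{\n(X-\eta)\cdot Z_x}{\xi\xi_x}.
\end{equation}

For a function $\Theta(s,x,\w)$, define the linear operator
\begin{equation}\label{e:L}
\cL_\Theta f=\begin{pmatrix}
\cD(q/c^2)+w^{-1}\p_x(wv)+x^{-1}\diver Z\\
\cD v+U'v+(1+\Theta)q_x+U'\vartheta\\
(\cD+1)(xZ)+(1+\Theta)\n q\\
(\cD+m')\vartheta
\end{pmatrix}.
\end{equation}
We also use the abbreviations
\[
\cG f=(f,\ f_s,\ \n f,\ mf_x,\ q_x,\ v_x,\ v/m),\qquad \cJ X=(X,X_s,\n X),\qquad \cJ^2=\cJ\cJ .
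\]
For a transported quantity such as $\theta$, we put $\cG\theta=(\theta,\theta_s,\n\theta,m\theta_x)$. Then \eqref{e:pert} takes the form
\begin{equation}\label{e:nonlinear}
\cL_\theta f=\cN:=\cN^0+\theta\cN^1 .
\end{equation}
Here $\cN^0$ and $\cN^1$ are convergent power series in the tensors $(\cG f,\cJ X,\cJ^2\eta)$, formed by products and contractions, with coefficients depending on $x$. The convergence is uniform in $x$, and \emph{each term either contains a factor from $\cJ^2\eta$ or is at least quadratic}.

This structure can be read off from \eqref{e:T}--\eqref{e:div}. The one term that needs comment is $\theta(h'(\xi)-h'(x))$, for which we use $\theta(\xi-x)=\theta\eta+\frac{x-b}{(1-b)m}\vartheta(X-\eta)$. The fourth component of $\cN$ is
\begin{equation}\label{e:N4}
\cN_4=-m\Big(\frac{Z\cdot\n\theta}\xi+\frac{\varpi}{\xi_x}m\theta_x\Big)
=-\frac{Z\cdot\n\vartheta}\xi-\frac\varpi{\xi_x}(m\vartheta_x-m'\vartheta).
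\end{equation}

\subsubsection{Boundary conditions}
The normal to the shock is parallel to $\w-\n X/(1+X)$, and its normal speed is
\[
D=(1+Y)\big(1+|\n X|^2(1+X)^{-2}\big)^{-1/2},\qquad Y:=X+X_s.
\]
The impermeability condition and the jump conditions therefore become
\begin{equation}\label{e:BC}
v|_{x=b}=0,\qquad f|_{x=1}=\cB X+\cN_{\rm sh},
\end{equation}
where
\[
\cB X=\big(\sH'(1)Y-h'(1)X,\ \ \sU'(1)Y-U'(1)X,\ \ -U_1\n X,\ \ \kappa AY\big).
\]
The remainder $\cN_{\rm sh}$ is a power series in $(\cJ X,\cJ\eta)$ of the same kind as $\cN^0$.

\begin{REMARK}
The definition of $v$ serves two purposes. It makes the condition on the piston linear and homogeneous. It also places a factor $x-b$ in front of every normal derivative of $Z$ and $\theta$. We cannot expect to bound $Z_x$ or $\theta_x$ themselves, because $m'(b)=3$ and so the flow compresses material layers near the piston at the rate $e^{-3s}$.
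\end{REMARK}

\subsubsection{Analytic norms}
Let $\p^I$ be a product of $|I|$ operators, each of which is $\p_s$ or the Lie derivative along one of the three coordinate rotations. We call these \emph{tangential} derivatives. They commute with $\n$, $\cL_0$, and $\cB$.

Given $\tau_0,\mu_0\in(0,1]$, fix
\[
\mu=\min\{\mu_0/3,\,1/40\},\qquad \delta=\frac{\mu}{8k_0+80},
\]
where $k_0$ is the absolute integer in Proposition \ref{p:decay}. The radius of analyticity will be
\[
\tau(s)=\frac{\tau_0}2\exp\Big(-\int_{-\infty}^s d\Big),\qquad d(s)=\delta\min\{1,e^{\delta s}\}.
\]
Note that $d\tau\sim e^{-\delta|s|}$. For a tensor field $g$ on $\R\times(b,1)\times\Sp$ or on $\R\times\Sp$, define
\begin{gather*}
[g]_{N,p,\beta}=\frac1{N!}\max_{|I|=N}\big\|e^{\beta|s|}\tau^N\p^Ig\big\|_{L^p},\\
\|g\|_{2,\beta}=\sup_N\,(N+1)^6[g]_{N,2,\beta},\qquad
\|g\|_{\infty,\beta}=\sup_N\,(N+1)^2[g]_{N,\infty,\beta}.
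\end{gather*}
Interior and boundary quantities are measured, respectively, by
\[
\|g\|_\beta=\|g\|_{2,\beta}+\|g\|_{\infty,\beta},\qquad
|g|_\beta=\sup_N\,(N+1)^{13/2}[g]_{N,2,\beta}+\|g\|_{\infty,\beta}.
\]
The entropy is transported, so it cannot decay in $L^\infty$ as $s\to+\infty$. For it we use
\[
\tn\theta=\|\cG\theta\|_{2,\mu/2}+\|\cG\theta\|_{\infty,*},
\]
where $*$ indicates that $e^{\beta|s|}$ is replaced by $e^{\frac\mu2\max\{-s,0\}}$. Finally,
\[
\|(f,X)\|=\|\cG f\|_\mu+|\cJ X|_\mu+\tn{\vartheta/m}.
\]
Implicit constants may depend on the Taylor flow, $\tau_0$, and $\mu_0$. They never depend on $N$, or on the final time when norms are restricted to a half-line $\{s\le T\}$.

\subsection{Main result, methodology, and related literature}

\begin{THEOREM}\label{t:main}
Let $1<\gamma\le2$, fix a Taylor flow with piston speed $b\le c_0/2$, and let $\tau_0,\mu_0\in(0,1]$. There exist $\e_0,C>0$ with the following property. Suppose that $0<\e\le\e_0$ and
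\begin{equation}\label{e:eta}
|\p^I\eta(s,\w)|\le\e\,|I|!\,\tau_0^{-|I|}e^{-\mu_0|s|}\qquad\text{for all }I,\ s\in\R,\ \w\in\Sp .
\end{equation}
Then the piston problem \eqref{e:Euler} for $\mathcal P(t)=\{r\le t(b+\eta(\log t,\w))\}$ has an entropy solution for all $t>0$. The gas is at rest outside an analytic shock surface $r=t(1+X(\log t,\w))$. Between the piston and the shock the flow is smooth, $|\rho-\brho(\xi)|\le C\e$, and
\begin{equation}\label{e:maindecay}
|\cJ X|+|u-U(\xi)\w|+|p-\bar p(\xi)|+(\xi-b-\eta)\,|\rho-\brho(\xi)|\le C\e\min\{t,t^{-1}\}^{\mu}.
\end{equation}
The solution satisfies $\|(f,X)\|\le C\e$ and is the only one that does.

If $\eta$ is independent of $\w$, the same conclusions hold among spherically symmetric flows for every piston speed.
\end{THEOREM}

For example, the piston radius may be $bt+\e t^2(1+t)^{-2}\mathcal Y(\w)$, where $\mathcal Y$ is any real analytic function on $\Sp$ and $\e$ is small. Since $\mu_0$ is arbitrary, the physical deformation $t\eta$ may also grow almost linearly in $t$.

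The symmetric piston problem has been studied by Chen \cite{Chen}, by Chen, Wang, and Zhang \cite{CWZ}, and by Chen, Chen, Wang, and Wang \cite{CCWW}. Zhou, Yu, and Zhang \cite{ZYZ} recently proved global well-posedness of spherically symmetric shock fronts near the self-similar solution, and \cite{Viscous} treats viscous piston-driven spherical shocks. The closest result without symmetry is due to Li, Witt, and Yin \cite{LWY}. They construct global shocks driven by a rapidly expanding pointed piston for the potential flow equation, which has neither vorticity nor entropy variation.

For the Euler equations, Majda \cite{Majda1,Majda2} proved linear stability and short-time existence of multidimensional shock fronts; see also \cite{Metivier,BS}. Among long-time results, Ginsberg and Rodnianski \cite{GR} treat irrotational shocks, and Cialdea \cite{Cialdea} treats radial perturbations of Guderley's converging shock. To our knowledge, Theorem \ref{t:main} is the first global stability result for the multidimensional piston problem that assumes neither symmetry nor irrotationality.

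We take from the work of Jang and Leslie \cite{JL} on expanding hyperelastic bodies, which builds on Had\v zi\'c and Jang \cite{HJ}, the view that expansion acts as damping in similarity variables. In \cite{JL}, a well-chosen unknown turns a nonlinear boundary condition into a homogeneous one. A divergence form matched to that condition then gives coercivity, and spatial derivatives are recovered from the equation afterwards. Our argument has analogous steps. The divergence form suited to a shock involves the perturbations of the Bernoulli function and of the mass flux. Their product is the classical acoustic energy flux \cite{Morfey}, and the jump conditions give it a sign.

Two further difficulties have no counterpart in \cite{JL}. First, vorticity enters the flux identity through a source that grows with the frequency. In Section \ref{ss:coercivity} we remove it by a frequency-dependent change of unknown and bound the remainder with explicit constants. The underlying splitting into acoustic and transported parts is familiar from aeroacoustics \cite{Goldstein}.

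Second, the nonlinear terms lose a derivative at the piston. We pay for this with a shrinking radius of analyticity, as in \cite{Nishida,Chemin}. That device requires decaying coefficients, and the coefficient $\theta$ of $\Grad q$ does not decay. We therefore keep it inside the linear operator. We also use Alinhac's idea \cite{Alinhac} of comparing the two flows at the same physical point.

The theorem leaves two questions open. We do not treat faster non-spherical pistons; the restriction on the speed is used only in Lemma \ref{l:resolvent}. We also do not treat perturbations of finite smoothness. The thinning shear layer on the piston suggests that high regularity may be necessary, but we do not prove this.

\section{Preliminaries}

We record the calculus of our norms, some facts about Taylor's flow, and the one result on shock stability that we take from the literature.

\subsection{Calculus for the analytic norms}
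The next two lemmas are proved in the Appendix. They also hold on half-lines $\{s\le T\}$.

\begin{LEMMA}\label{l:calculus}
\begin{enumerate}[label=(\alph*)]
\item We have $\|gg'\|_{\infty,\beta+\beta'}\lesssim\|g\|_{\infty,\beta}\|g'\|_{\infty,\beta'}$ and
\[
\|gg'\|_{2,\beta}\lesssim\|g\|_{2,\beta_1}\|g'\|_{\infty,\beta-\beta_1}+\|g\|_{\infty,\beta_2}\|g'\|_{2,\beta-\beta_2}.
\]
In particular $\|gg'\|_{\beta+\beta'}\lesssim\|g\|_\beta\|g'\|_{\beta'}$. Likewise $|gg'|_{\beta+\beta'}\lesssim|g|_\beta|g'|_{\beta'}$.
\item For $|\beta|\le1$,
\begin{gather*}
[(g_s,\n g)]_{N,p,\beta-\delta}\lesssim[g]_{N,p,\beta}+(N+1)[g]_{N+1,p,\beta},\\
[g]_{N,\infty,\beta-2\delta}\lesssim(N+1)^2\max_{0\le i\le2}[(g,g_x)]_{N+i,2,\beta}.
\end{gather*}
\end{enumerate}
\end{LEMMA}

\begin{LEMMA}\label{l:transport}
Let $(\cD+a_0)\zeta=F$ and $\zeta|_{x=1}=\zeta_1$.
\begin{enumerate}[label=(\alph*)]
\item If $a_0\in\{1,m'\}$ and $0<\beta\le\frac12$, then $\|\cG\zeta\|_{\infty,\beta}\lesssim\|F\|_{\infty,\beta+2\delta}+\|\zeta_1\|_{2,\beta+3\delta}$. The bound at order $N$ uses $F$ up to order $N+1$ and $\zeta_1$ up to order $N+3$.
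\item If $a_0=0$, then $\tn\zeta\lesssim\|F\|_\mu+|\zeta_1|_\mu$.
\end{enumerate}
\end{LEMMA}

\subsection{The background solution}
Put
\[
M=\frac mc,\qquad \sn=\frac1{1-M^2},\qquad \se=\sn-1,\qquad \nu=-\frac{U'}2=\frac{\sn U}x .
\]

\begin{LEMMA}\label{l:background}
\begin{enumerate}[label=(\alph*)]
\item On $[b,1]$ we have $0<\nu\le1$, $m'=1+2\nu$, and $(wm)'=3w$.
\item We have $U_1\le b^3$. In particular, $U_1\le\frac18$ if $b\le c_0/2$.
\item We have $0<\kappa A\le\min\{U_1^2,U_1/2\}$ and
\begin{equation}\label{e:Hugoniot}
\sH'(1)-\kappa\sU'(1)=\kappa U_1,\qquad \sU'(1)-\frac{\kappa\sH'(1)}{c^2(1)}=U_1-\kappa A.
\end{equation}
\end{enumerate}
\end{LEMMA}

\begin{proof}
By \eqref{e:Taylor}, $U$ is positive, the functions $U$, $c$, $\brho$ are decreasing, and $m'=1+2\nu$. The identity $(wm)'=3w$ is conservation of mass. From \eqref{e:RH} and $c_0^2=1-\frac{\gamma+1}2U_1$ we find
\[
c^2(1)=\kappa\big(1+\tfrac{\gamma-1}2U_1\big)\ge\kappa .
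\]
Hence $mx\le c^2$ at $x=1$, and by monotonicity on all of $[b,1]$. This is equivalent to $\nu\le1$.

For (b), integrate $(wm)'=3w$ to get $\kappa\brho(1)=3\int_b^1\brho x^2\,dx\ge\brho(1)(1-b^3)$.

For (c), differentiate \eqref{e:RH} at $D=1$. The second relation gives the first identity in \eqref{e:Hugoniot}. The first relation gives the second identity, since $\log\rho$ has derivative $\sH'(1)/c^2(1)-A$. The third relation gives $h(1)A+\sH'(1)=U_1+\kappa\sU'(1)$, so that $h(1)A=U_1^2$. Thus
\[
\kappa A=\frac{(\gamma-1)U_1^2}{1+\frac{\gamma-1}2U_1},
\]
and the stated bounds follow from $\gamma\le2$ and $(\gamma-1)U_1<\frac{2(\gamma-1)}{\gamma+1}\le\frac23$.
\end{proof}

\subsection{The local estimate at the shock}
Most of our work concerns the linear problem
\begin{equation}\label{e:linear}
\cL_\Theta f=F,\qquad v|_{x=b}=0,\qquad f|_{x=1}=\cB X+g.
\end{equation}
For small $\Theta$ this system is symmetrizable hyperbolic with constant multiplicities, and $x=1$ is noncharacteristic. When $\Theta=0$, its principal part at $x=1$ is the linearized shock problem with no upstream perturbation. Compressive shocks in an ideal polytropic gas satisfy the uniform Lopatinskii condition \cite{Majda1}, \cite[Chapter 15]{BS}, and this condition is open. The basic $L^2$ estimate of Majda \cite{Majda1}, in the version for Lipschitz coefficients \cite{Metivier}, \cite[Chapter 12]{BS}, therefore gives the following.

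\begin{THEOREM}[Majda, M\'etivier]\label{t:Majda}
There are $\Gamma_*,C>0$ such that the following holds whenever $\Theta$ is sufficiently small in $W^{1,\infty}(\{x\ge\frac{1+b}2\})$. Let $(f,X)$ be an $H^1$ solution of \eqref{e:linear} that vanishes for large negative $s$, with $f$ supported in $\{x\ge\frac{1+b}2\}$. Then for $\Gamma\ge\Gamma_*$, with $L^2$ norms over any half-line $\{s\le T\}$,
\[
\|e^{-\Gamma s}(\Gamma X,X_s,\n X)\|_{L^2}\le C\big(\Gamma^{-1/2}\|e^{-\Gamma s}F\|_{L^2}+\|e^{-\Gamma s}g\|_{L^2}\big).
\]
\end{THEOREM}

The cited estimate is stated in a half-space and has the additional term $\Gamma^{1/2}\|e^{-\Gamma s}f\|_{L^2}$ on the left. Terms of order zero, including those produced by a finite partition of unity on $\Sp$, are therefore absorbed for large $\Gamma$.

\section{Equivalence of energies}

We now show that tangential $L^2$ norms control all the others. Fix $\beta\in[\mu,2\mu]$. For $10\le J\le\infty$, define
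\begin{align*}
\cE_\tg^{\le J}&=\sup_{N\le J}\Big((N+1)^6[(f,f_s,\n f)]_{N,2,\beta}+(N+1)^{13/2}[\cJ X]_{N,2,\beta}\Big),\\
\cE_\tot^{\le J}&=\cE_\tg^{\le J}+\sup_{N\le J}(N+1)^6[\cG f]_{N,2,\beta}+\sup_{N\le J-4}(N+1)^2[\cG f]_{N,\infty,\beta-5\delta},\\
\cS&=\|F\|_{\beta+\mu/4}+|g|_{\beta+\mu/4}.
\end{align*}
We omit the superscript when $J=\infty$. We also write $\mathfrak q=(0,q_x,\n q,0)$, so that $\cL_\Theta f=\cL_0f+\Theta\mathfrak q$.

\begin{LEMMA}\label{l:equiv}
If $\tn\Theta$ is sufficiently small and $(f,X)$ solves \eqref{e:linear} on $\{s\le T\}$ with $\cE_\tot^{\le J}<\infty$, then $\cE_\tot^{\le J}\lesssim\cE_\tg^{\le J}+\cS$, uniformly in $J$ and $T$.
\end{LEMMA}

\begin{proof}
Consider $\cL_0f=F-\Theta\mathfrak q$. Its first two components can be solved for $(q_x,v_x)$, because $m<c$, and the last two can be solved for $(mZ_x,m\vartheta_x)$. Since $v|_{x=b}=0$, Hardy's inequality bounds $v/m$ by $v_x$. Hence, for $p\in\{2,\infty\}$ and any rate $\beta'$,
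\begin{equation}\label{e:recover}
[\cG f]_{N,p,\beta'}\lesssim[(f,f_s,\n f)]_{N,p,\beta'}+[F]_{N,p,\beta'}+[\Theta\mathfrak q]_{N,p,\beta'}.
\end{equation}
By Lemma \ref{l:calculus}(a) and $5\delta\le\mu/2$, the last term contributes at most $C\tn\Theta\cE_\tot^{\le J}$ to either supremum in $\cE_\tot^{\le J}$. The truncation causes no difficulty, since a factor estimated in $L^\infty$ within an $L^2$ product carries at most $N/2$ derivatives. This bounds the $L^2$ part of $\cE_\tot^{\le J}$ by $C(\cE_\tg^{\le J}+\cS+\tn\Theta\cE_\tot^{\le J})$.

Lemma \ref{l:calculus}(b) gives the same bound for $q$, $v$, and their first tangential derivatives in $\|\cdot\|_{\infty,\beta-3\delta}$, up to order $J-3$. Next apply Lemma \ref{l:transport}(a) to $xZ$ and $\vartheta$, whose sources are $F_3-(1+\Theta)\n q$ and $F_4$. This gives the bound for $\cG Z$ and $\cG\vartheta$ in $\|\cdot\|_{\infty,\beta-5\delta}$, up to order $J-4$. We conclude by using \eqref{e:recover} with $p=\infty$ and absorbing the term $\tn\Theta\cE_\tot^{\le J}$.
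\end{proof}

\section{Stability}

Throughout this section we assume either that $b\le c_0/2$ or that all functions are spherically symmetric. Theorem \ref{t:main} rests on the following linear result.

\begin{THEOREM}\label{t:linear}
There is $\e_1>0$ such that, if $\tn\Theta\le\e_1$, $\beta\in[\mu,2\mu]$, and $\cS<\infty$, then \eqref{e:linear} has a unique solution for $s\in\R$ with $\cE_\tot<\infty$. It satisfies
\[
\|\cG f\|_{\beta-\mu/4}+|\cJ X|_{\beta-\mu/4}\lesssim\cE_\tot\lesssim\cS .
\]
\end{THEOREM}

We first deduce the main theorem from this statement.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\e\le R\ll1$, and consider the complete metric space of pairs $(f,X)$ with $v|_{x=b}=0$ and $\|(f,X)\|\le R$. By \eqref{e:eta}, $|\cJ^2\eta|_{2\mu}\lesssim\e$. We also have $\|\cG\theta\|_0\lesssim\tn\theta$ for $\theta=\vartheta/m$. Lemma \ref{l:calculus}(a), the structure of \eqref{e:nonlinear}, and \eqref{e:N4} therefore give
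\begin{equation}\label{e:Nest}
\|\cN\|_{2\mu}+|\cN_{\rm sh}|_{2\mu}+\|\cN_4/m\|_\mu\lesssim\e+R^2 .
\end{equation}
In these norms the three terms are Lipschitz functions of $(f,X)$, with constant $O(R)$.

Let $(\hat f,\hat X)$ solve \eqref{e:linear} with $\Theta=\theta$, $F=\cN$, and $g=\cN_{\rm sh}$. Theorem \ref{t:linear} with $\beta=\frac74\mu$ gives
\begin{equation}\label{e:better}
\|\cG\hat f\|_{3\mu/2}+|\cJ\hat X|_{3\mu/2}\lesssim\e+R^2 .
\end{equation}
Since $\cD(\hat\vartheta/m)=\cN_4/m$, Lemma \ref{l:transport}(b) gives the same bound for $\tn{\hat\vartheta/m}$. Thus $(f,X)\mapsto(\hat f,\hat X)$ preserves the ball if $R=C\e$, with $C$ large and $\e$ small.

For two elements of the ball, indexed by $(1)$ and $(2)$, we have
\[
\cL_{\theta^{(1)}}(\hat f^{(1)}-\hat f^{(2)})=\cN^{(1)}-\cN^{(2)}-(\theta^{(1)}-\theta^{(2)})\hat{\mathfrak q}^{(2)} .
\]
By \eqref{e:better}, the $\|\cdot\|_{3\mu/2}$ norm of the right side is at most $CR$ times the distance between the two elements. Theorem \ref{t:linear} with $\beta=\frac54\mu$ and Lemma \ref{l:transport}(b) now show that the map is a contraction.

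The fixed point solves \eqref{e:nonlinear} and \eqref{e:BC}, and its tangential derivatives of all orders are bounded. For $x>b$ the surfaces $x=\mathrm{const}$ are noncharacteristic, since $\varpi$ is small and $0<m<c$. Solving \eqref{e:pert} for $f_x$ and differentiating shows that the flow is smooth there. The shock speed is close to $1>c_0$, so the shock is admissible. Finally, \eqref{e:maindecay} follows from the $L^\infty$ bounds with $N=0$, because $\xi-b-\eta\sim m$.
\end{proof}

It remains to prove Theorem \ref{t:linear}. We combine an estimate that loses no derivatives but gives no decay with one that gives decay but loses derivatives. All norms below are taken over a half-line $\{s\le T\}$.

\subsection{Higher-order energy estimate}
Define
\[
\Gamma_N=1+Nd,\qquad W_N=\frac{\Gamma_N^{1/2}\,e^{\beta|s|}\tau^{N-1}}{N!\,d}.
\]
Then $\Gamma_N\ge(N+1)d$ and
\begin{equation}\label{e:Wprop}
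0\le\Gamma_N'\le\delta\Gamma_N,\qquad |W_N'/W_N+Nd|\le\beta+3\delta .
\end{equation}
Set
\begin{align*}
E_N&=\max_{|I|=N}\big(\|\Gamma_N^{1/2}W_N\p^If\|_{L^2}+\|W_N(\Gamma_N\p^IX,\p^IX_s,\p^I\n X)\|_{L^2}\big),\\
E_N^{\rm low}&=\max_{|I|=N}\big(\|W_N\p^If\|_{L^2}+\|W_N\p^IX\|_{L^2}\big).
\end{align*}
The lower bound on $\Gamma_N$ implies
\begin{equation}\label{e:EtoE}
\cE_\tg^{\le J}\lesssim\sup_{N\le J+1}(N+1)^6E_N .
\end{equation}

\begin{LEMMA}\label{l:high}
Let $\tn\Theta\le\e_1$ be small, and let $(f,X)$ be a tangentially smooth solution of \eqref{e:linear}. If $N\le J+1$ and $E_N^{\rm low}<\infty$, then
\begin{equation}\label{e:high}
E_N\lesssim(N+1)^{-6}\big(\cS+\e_1\cE_\tot^{\le J}\big)+E_N^{\rm low}.
\end{equation}
\end{LEMMA}

\begin{proof}
Let $|I|=N$. The pair $(f^I,X^I)=\p^I(f,X)$ solves \eqref{e:linear} with data
\[
F^I=\p^IF-\big(\p^I(\Theta\mathfrak q)-\Theta\p^I\mathfrak q\big),\qquad g^I=\p^Ig.
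\]
We drop the subscript $N$ from $\Gamma_N$ and $W_N$.

\emph{The shock.} Choose a partition of unity $\sum\psi_i^2=1$ in $s$, with bounded overlap, such that $\psi_i$ is supported in an interval of length $\sim\Gamma(s_i)^{-1/2}$ around a point $s_i$ and $|\psi_i'|\lesssim\Gamma^{1/2}$. By \eqref{e:Wprop}, on this interval $W$ is comparable to a constant multiple of $e^{-(\Gamma(s_i)+\Gamma_*)s}$. Apply Theorem \ref{t:Majda} to $\psi_i(f^I,X^I)$, with $f^I$ also multiplied by a fixed cutoff equal to $1$ near $x=1$, and sum the squares. The cutoffs produce errors bounded by $\|Wf^I\|_{L^2}+\|\Gamma^{1/2}WX^I\|_{L^2}$. After applying Young's inequality to the second of these, we get
\[
\|W(\Gamma X^I,X^I_s,\n X^I)\|_{L^2}\lesssim\|\Gamma^{-1/2}WF^I\|_{L^2}+\|Wg^I\|_{L^2}+E_N^{\rm low}.
\]
By the boundary condition, the right side also bounds $\|Wf^I|_{x=1}\|_{L^2}$.

\emph{The interior.} Pair the equation for $f^I$ with
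\[
W^2w\Big(q^I,\ \frac{v^I}{1+\Theta},\ \frac{Z^I}{x(1+\Theta)},\ \vartheta^I\Big)
\]
and integrate by parts. The only derivative of $\Theta$ that appears is $\cD\Theta$, which is bounded. The flux at $x=b$ vanishes because $m=v^I=0$ there, and the term at $s=T$ has a favorable sign. By \eqref{e:Wprop},
\[
\|\Gamma^{1/2}Wf^I\|_{L^2}\lesssim\|\Gamma^{-1/2}WF^I\|_{L^2}+\|Wf^I|_{x=1}\|_{L^2}+\|Wf^I\|_{L^2}.
\]

\emph{The sources.} We have $\Gamma^{-1/2}W=e^{\beta|s|}\tau^N/(N!\,d\tau)$ and $\Gamma\le N+1$. So $\p^IF$ and $g^I$ contribute at most $C(N+1)^{-6}\cS$. Each term of the commutator has $j\ge1$ derivatives on $\Theta$ and $N-j\le J$ on $\mathfrak q$. If $j\le N/2$, we use the fact that $\tn\Theta$ controls the first derivatives of $\Theta$ with no factor of $\tau$. This gives, for $|I'|=j$,
\begin{equation}\label{e:keycomm}
\frac{\tau^j|\p^{I'}\Theta|}{j!\,d\tau}\lesssim\frac{\e_1}{j^2}\cdot\frac{e^{-\frac\mu2\max\{-s,0\}}}{d}\lesssim\frac{\e_1}{j^2},
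\end{equation}
and we put $\mathfrak q$ in $L^2$. If $j>N/2$, we use $[\Theta]_{j,2,\mu/2}[\mathfrak q]_{N-j,\infty,\beta-5\delta}$, which suffices because $6\delta\le\mu/2$. Summing over $j$ gives $C\e_1(N+1)^{-6}\cE_\tot^{\le J}$.
\end{proof}

\subsection{Coercivity estimates}\label{ss:coercivity}
To control $E_N^{\rm low}$ we need decay for the operator $\cL_0$.

\begin{PROP}\label{p:decay}
There is an absolute integer $k_0$ with the following property. Let $\Theta=0$, and suppose that $F$, $g$, and all their tangential derivatives are in $L^2(\{s\le T\})$. Then \eqref{e:linear} has a unique solution with the same property. If $V(s)>0$ and $e^{-s/10}V(s)$ is nonincreasing, then
\[
\|Vf\|_{L^2}+\|VX\|_{L^2}\lesssim\sum_{|I|\le k_0}\big(\|V\p^IF\|_{L^2}+\|V\p^Ig\|_{L^2}\big),
\]
with a constant independent of $V$.
\end{PROP}

We prove this by expanding in scalar and vector spherical harmonics of degree $\ell$ and replacing $\p_s$ by $\lambda\in\mathbb C$.

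\begin{LEMMA}\label{l:resolvent}
For every $\ell\ge0$ and $\re\lambda\ge-\frac1{10}$, the resulting problem on $(b,1)$ has a unique solution. It depends holomorphically on $\lambda$, and for an absolute integer $k_0$,
\[
\|f\|_{L^2(b,1)}+|X|\lesssim(1+\ell+|\lambda|)^{k_0}\big(\|F\|_{L^2(b,1)}+|g|\big).
\]
\end{LEMMA}

\begin{proof}
Write $\sR$ for any quantity bounded by the right side with some absolute exponent. Put
\[
\Lambda=\lambda+1,\qquad \alpha=\re\Lambda\ge\tfrac9{10},\qquad Y=\Lambda X,\qquad K=\ell(\ell+1)\frac{m^2}{x^2}.
\]
We use the variable $y=-\int_x^1dx'/m\in(-\infty,0]$, and a dot denotes $\p_y=m\p_x$. By Lemma \ref{l:background},
\begin{equation}\label{e:rates}
\dot m=(1+2\nu)m,\qquad \p_y(w/m)=(1-4\nu)\,w/m,\qquad \dot K=GK,
\end{equation}
where $G=4\nu+2U/x$ satisfies $6\nu-2\se\le G\le6\nu\le6$.

\emph{Step 1: Divergence form.} An equation $(\lambda-m\p_x+a_0)\zeta=\tilde F$ with $a_0\ge0$ has a unique solution with given $\zeta(1)$, and
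\begin{equation}\label{e:L2transport}
\|\zeta\|_{L^2}\lesssim\|\tilde F\|_{L^2}+|\zeta(1)|.
\end{equation}
To see this, multiply by $w\bar\zeta$, integrate over $(x,1)$, and use $(wm)'=3w$ and $\re\lambda+\frac32>0$. The divergence-free part of $xZ$ solves such an equation with data independent of $X$, so it is bounded by $\sR$. We may thus assume that $xZ=\n\phi$, and we identify $F_3$ with its potential. Define
\[
P=q-mv,\qquad Q=mv-M^2q,\qquad B=P+\Lambda\phi,
\]
so that $q=\sn(P+Q)$ and $mv=\se P+\sn Q$. Here $P$ is the Bernoulli perturbation, $Q/m$ is the acoustic mass flux divided by $\brho$, and $B$ measures vorticity. Using \eqref{e:rates}, we can write the first three equations of \eqref{e:linear} as
\begin{equation}\label{e:PQB}
\begin{aligned}
\dot P&=-\Lambda(\se P+\sn Q)+2\nu m\vartheta+mF_2,\\
\dot Q&=(4\nu-1)Q-(\Lambda+2)\se(P+Q)+K(B-P)/\Lambda+m^2F_1,\\
\dot B&=\Lambda B+2\nu m\vartheta+mF_2-\Lambda F_3 .
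\end{aligned}
\end{equation}
When $\ell=0$, the unknowns $\phi$ and $B$ are absent. By \eqref{e:Taylor} and \eqref{e:Hugoniot}, the values at the shock are, up to errors $\sR$,
\begin{equation}\label{e:shockdata}
P=\kappa U_1Y,\qquad Q=\kappa\Big(U_1-\kappa A+\frac{2U_1}\Lambda\Big)Y,\qquad B=-U_1^2Y,\qquad\vartheta=\kappa AY.
\end{equation}

\emph{Step 2: The transported quantities.} Let $\vartheta^Y$ and $B^Y$ be the parts of $\vartheta$ and $B$ that are proportional to $Y$. By \eqref{e:L2transport}, the remaining parts are bounded by $\sR$ in $L^2(dx)$. We have $\vartheta^Y=mAYe^{\lambda y}$. Setting $S=2\nu m\vartheta^Y$ and $\mathcal I(y)=\int_y^0\nu$, we get from \eqref{e:rates}
\begin{equation}\label{e:S}
|S|=2\nu\kappa^2A|Y|\,e^{(\alpha+1)y-4\mathcal I}.
\end{equation}
Now $\dot B^Y=\Lambda B^Y+S$, while $\kappa^2A\le U_1^2$ and $\int2\nu e^{-4\mathcal I}dy\le\frac12$. Hence
\begin{equation}\label{e:B}
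|B^Y|\le\tfrac32U_1^2|Y|e^{\alpha y}.
\end{equation}

\emph{Step 3: Removing the vortical wave.} The source $KB^Y/\Lambda$ in \eqref{e:PQB} is not bounded uniformly in $(\ell,\lambda)$. To remove it, put
\[
\chi=\frac K{|\Lambda|^2},\qquad\sigma=\frac\chi{1+\chi},\qquad\tP=P-\sigma B^Y,\qquad\tQ=Q+\sigma B^Y.
\]
Since $\sn-\se=1$, $\dot\sigma=G\sigma(1-\sigma)$, and $K(1-\sigma)/\Lambda=\sigma\bar\Lambda$, we obtain
\begin{equation}\label{e:tilde}
\begin{aligned}
\p_y\tP&=-\Lambda(\se\tP+\sn\tQ)+r_1+mR_1,\\
\p_y\tQ&=(4\nu-1)\tQ-(\Lambda+2)\se(\tP+\tQ)-K\tP/\Lambda+r_2+m^2R_2,
\end{aligned}
\end{equation}
where $\|R_i\|_{L^2(dx)}\le\sR$ and
\[
r_1=-G\sigma(1-\sigma)B^Y+(1-\sigma)S,\qquad
r_2=\sigma\big(G(1-\sigma)+2\alpha+1-4\nu\big)B^Y+\sigma S.
\]

\emph{Step 4: The flux identity.} Define a weight $\Phi$ by
\[
\Phi(0)=1,\qquad \dot\Phi/\Phi=1-4\nu+(2\alpha+2)\se+\tfrac13G\sigma .
\]
By \eqref{e:rates}, $\Phi\lesssim1/m$. If $\alpha$ is bounded, then also $\Phi\gtrsim(1+\ell)^{-1}/m$. For the flux $\Pi=\re(\tP\,\overline{\tQ})$, the system \eqref{e:tilde} gives
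\begin{multline*}
\Phi^{-1}\p_y(\Phi\Pi)=-\alpha\sn|\tQ|^2-\big((\alpha+2)\se+\alpha\chi\big)|\tP|^2+\tfrac13G\sigma\Pi\\
+\re\big((r_1+mR_1)\overline{\tQ}+(r_2+m^2R_2)\overline{\tP}\big).
\end{multline*}
Since $\frac13G\sigma\le2\sigma\le\sqrt\chi$, the term containing $\Pi$ on the right is at most $\frac12(|\tQ|^2+\chi|\tP|^2)$. At the piston $\Phi\Pi\to0$, because $v(b)=0$ and $\sigma=O(m^2)$.

We integrate in $y$, using three quarters of the remaining dissipation $(\alpha-\frac12)(|\tQ|^2+\chi|\tP|^2)$ to absorb $r_1$ and $r_2$. The terms with $R_1$ and $R_2$ are absorbed by the rest, as $\se\sim m^2$ and $dy=dx/m$. The result is
\begin{equation}\label{e:flux}
\Pi(0)+\frac1{20}\int\Phi\big(|\tQ|^2+\se|\tP|^2\big)dy\le\frac{\mathcal R^2}{3(\alpha-\frac12)}+\sR^2,
\end{equation}
where $\mathcal R^2=\int\Phi\,(|r_1|^2+|r_2|^2/\chi)\,dy$. The term with $r_2$ is absent if $\ell=0$.

\emph{Step 5: The remainder.} The terms with $S$ contribute $(1-\sigma)|S|^2$ to $|r_1|^2+|r_2|^2/\chi$. We have $\Phi\le e^{y+4\mathcal I}$, and $e^{(2\alpha+3)y}\le e^{-4\mathcal I}$ because $\nu\le1$. Thus \eqref{e:S} yields
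\begin{equation}\label{e:Sint}
\int\Phi|S|^2dy\le(\kappa^2A)^2|Y|^2\int4\nu e^{-8\mathcal I}dy\le\tfrac12(\kappa^2A)^2|Y|^2 .
\end{equation}
The terms with $B^Y$ contribute at most $\sigma(1-\sigma)\big(9+(2\alpha+3)^2\big)|B^Y|^2$. The logarithmic derivative of $\Phi\sigma^{1/3}$ is
\[
1-4\nu+(2\alpha+2)\se+\tfrac13G\ge1-2\nu\ge-1,
\]
so $\Phi\sigma^{1/3}\le e^{-y}$. Moreover $\sigma^{2/3}(1-\sigma)\le\frac13$. By \eqref{e:B}, \eqref{e:Sint}, and the triangle inequality,
\begin{equation}\label{e:cost}
\frac{\mathcal R^2}{3(\alpha-\frac12)}\le\frac{U_1^4|Y|^2}{3(\alpha-\frac12)}\Bigg(\sqrt{\frac{3\big(9+(2\alpha+3)^2\big)}{4(2\alpha-1)}}+\sqrt{\frac12}\Bigg)^2\le32\,U_1^4|Y|^2 .
\end{equation}
Indeed, the coefficient of $U_1^4|Y|^2$ decreases in $\alpha$, and at $\alpha=\frac9{10}$ it is less than $6.19^2/1.2<32$.

\emph{Step 6: The sign at the shock.} By \eqref{e:shockdata}, up to errors $\sR$,
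\[
\tP(0)=U_1Y(\kappa+\sigma U_1),\qquad
\tQ(0)=U_1Y\Big(\kappa-\frac{\kappa^2A}{U_1}+\frac{2\kappa}\Lambda-\sigma U_1\Big).
\]
Suppose $b\le c_0/2$. Then $U_1\le\frac18$ and $\kappa A\le U_1^2$, so
\[
\Pi(0)+\sR|Y|+\sR^2\ge\kappa(\kappa^2-U_1)U_1^2|Y|^2\ge\tfrac{287}{512}\,U_1^2|Y|^2 .
\]
On the other hand, \eqref{e:cost} is at most $\frac12U_1^2|Y|^2$.

Now suppose $\ell=0$ and $b$ is arbitrary. Then $\sigma=0$ and $\kappa A\le U_1/2$. The lower bound becomes $\frac12\kappa^2U_1^2|Y|^2$, while \eqref{e:Sint} bounds the first term on the right of \eqref{e:flux} by $\frac19\kappa^2U_1^2|Y|^2$.

In both cases \eqref{e:flux} gives $|Y|\le\sR$. For $\alpha$ in a bounded range, it also bounds $\tP$ and $\tQ/m$ by $\sR$ in $L^2(dx)$, and hence $q$, $v$, and $\phi=(B-P)/\Lambda$. For large $\alpha$ we use instead the interior energy identity from the proof of Lemma \ref{l:high}, which gives
\[
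(\alpha-C)\|f\|_{L^2}^2\lesssim\|F\|_{L^2}^2+|f(1)|^2\le\sR^2 .
\]

For existence, fix $X$ and solve for $\vartheta$ and $B$. Then integrate inward from $x=1$ the system for $(P,Q/m)$, which has bounded coefficients in the variable $x$. The condition $v(b)=0$ is a single affine equation for $X$, with coefficients holomorphic in $\lambda$. The estimate just proved shows that the coefficient of $X$ is nonzero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:decay}]
The solution operator of Lemma \ref{l:resolvent} is holomorphic and polynomially bounded for $\re\lambda\ge-\frac1{10}$. By the Paley--Wiener theorem it defines a causal operator, which is the same on the lines $\re\lambda=0$ and $\re\lambda=-\frac1{10}$. Existence and uniqueness on $\{s\le T\}$ follow by extending the data, or a given solution, past $s=T$ with a cutoff.

For $T'\le T$, extend the data past $T'$ by an operator bounded in $H^{k_0}$, and apply Plancherel's theorem on $\re\lambda=-\frac1{10}$. This gives the estimate with the weight $e^{s/10}\mathbf 1_{s\le T'}$. On $\{s\le T\}$, the function $V^2$ is a superposition, with a positive measure in $T'$, of the squares of these weights.
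\end{proof}

\subsection{Estimates of the lower-order terms}
Suppose $\cE_\tot<\infty$ on $\{s\le T\}$, and let $V_N=\Gamma_N^{-k_0-7}W_N$. By \eqref{e:Wprop}, $e^{-s/10}V_N$ is nonincreasing. Since $\Gamma_N\gtrsim(N+1)e^{-\delta|s|}$ and $(2k_0+7)\delta\le\mu/4$, we have
\[
V_N\lesssim(N+1)^{-6}\,e^{(\beta+\mu/4)|s|}\frac{\tau^{N+i}}{(N+i)!},\qquad 0\le i\le k_0 .
\]
We apply Proposition \ref{p:decay} to $\p^I(f,X)$, now treating $\Theta\mathfrak q$ as a source. Because of the factor $(N+1)^{-6}$ above, we may always put $\Theta$ in $L^2$, where it does decay:
\[
[\Theta\mathfrak q]_{N,2,\beta+\mu/4}\le\sum_{j=0}^N[\Theta]_{j,2,\mu/2}\,[\mathfrak q]_{N-j,\infty,\beta-5\delta}\lesssim\e_1\cE_\tot .
\]
It follows that
\begin{equation}\label{e:low}
\max_{|I|=N}\big(\|V_N\p^If\|_{L^2}+\|V_N\p^IX\|_{L^2}\big)\lesssim(N+1)^{-6}(\cS+\e_1\cE_\tot).
\end{equation}
In particular, each $E_N^{\rm low}$ is finite.

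\subsection{Assembling the estimates}

\begin{proof}[Proof of Theorem \ref{t:linear}]
\emph{The a priori bound.} For every $\epsilon>0$ we have $W_N\le\epsilon\,\Gamma_N^{1/2}W_N+C_\epsilon V_N$. We combine this with \eqref{e:high}, \eqref{e:low}, \eqref{e:EtoE}, and Lemma \ref{l:equiv}. For small $\e_1$, any solution with $\cE_\tot<\infty$ on $\{s\le T\}$ then satisfies
\begin{equation}\label{e:apriori}
\cE_\tot+\sup_N\,(N+1)^6E_N\lesssim\cS,
\end{equation}
uniformly in $T$. Lemma \ref{l:calculus}(b) supplies the $L^\infty$ part of $|\cJ X|_{\beta-\mu/4}$. This proves the estimate and uniqueness.

\emph{Existence for $s\le0$.} If $\Theta=0$, Proposition \ref{p:decay} provides a tangentially smooth solution. The terms with $\e_1$ or $\tn\Theta$ are then absent from all our estimates, so \eqref{e:apriori} holds without any finiteness assumption. For general $\Theta$, the definition of $\tn\Theta$ and Lemma \ref{l:calculus}(a) give $\|\Theta\mathfrak q\|_{\beta+\mu/4}\lesssim\e_1\cE_\tot$ on $\{s\le0\}$. A Neumann series therefore solves the problem on this half-line.

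\emph{Continuation.} Suppose that a solution with $\cE_\tot<\infty$ exists on $\{s\le T\}$ for some $T\ge0$. By the $L^\infty$ bounds, the Taylor series in $s$ of $\cG f$ and $\cJ X$ at $s=T$ converge uniformly, together with all tangential derivatives, up to $T'=T+\tau(T)/2$. The functions $\Theta$, $F$, and $g$ are analytic in $s$. So these series extend the solution to $\{s\le T'\}$, where each $E_N$ and each $\cE_\tot^{\le J}$ with $J<\infty$ is finite.

Apply \eqref{e:high} on $\{s\le T'\}$. The part of $E_N^{\rm low}$ coming from $s\le T$ is $O((N+1)^{-6})$ by \eqref{e:apriori}. The part coming from $[T,T']$ is absorbed by the left side for all large $N$, since $\Gamma_N\ge N\delta$ there. Only finitely many $N$ remain, so \eqref{e:EtoE} and Lemma \ref{l:equiv} give
\[
\cE_\tot^{\le J}\le C'+C\e_1\cE_\tot^{\le J}.
\]
Here $C'<\infty$ is independent of $J$, and $C$ is independent of $J$ and $T'$. Hence $\cE_\tot<\infty$ on $\{s\le T'\}$, and \eqref{e:apriori} holds there. Since $\tau$ is positive and continuous, repeated extension reaches every finite time. Letting $T\to\infty$ in \eqref{e:apriori} completes the proof.
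\end{proof}

\appendix
\section*{Appendix}

\textbf{\underline{Proof of Lemma \ref{l:calculus}.}}
Lie derivatives along rotations act as derivations on tensor products and commute with contractions. Leibniz's rule and H\"older's inequality therefore give
\[
[gg']_{N,p,\beta}\le\sum_{j=0}^N[g]_{j,p_j,\beta_j}\,[g']_{N-j,p_j',\beta-\beta_j},\qquad \frac1{p_j}+\frac1{p_j'}=\frac1p,
\]
with any choice of exponents and rates in each term. Put the factor with fewer derivatives in $L^\infty$. The other factor has order at least $N/2$ and supplies the required power of $N+1$, while $\sum_j(j+1)^{-2}<\infty$. This proves (a).

For (b), recall that $\tau^{-1}\lesssim e^{\delta|s|}$ and that $|\n g|\lesssim\sum_{|I|\le1}|\p^Ig|$ pointwise. This gives the first inequality. For the second, use the embeddings $H^1(b,1)\subset L^\infty$ and $H^2((s_0-1,s_0)\times\Sp)\subset L^\infty$, applied to $\tau^N\p^Ig$. A derivative falling on $\tau^N$ costs a factor $O(N+1)$. A derivative falling on $g$ costs $(N+1)\tau^{-1}$ after normalization. \qed

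\medskip
\textbf{\underline{Proof of Lemma \ref{l:transport}.}}
Let $E(s)=e^{\beta|s|}$ in case (a). In case (b), let $E(s)=e^{\frac\mu2\max\{-s,0\}}$ and $\beta=\mu/2$. Followed backward in time from a point with $x>b$, a characteristic of $\cD$ reaches $x=1$ in finite time. Along it, $E(s)\exp(-\int_{s'}^sa_0)\le E(s')$ for $s'\le s$. For $|I|=N$ and $0\le N'\in\{N-1,N\}$, we obtain
\[
E\tau^{N'}|\p^I\zeta|(s)\le\big\|E\tau^{N'}\p^I\zeta_1\big\|_{L^\infty}+\int_{-\infty}^s\Big(\frac{\tau(s)}{\tau(s')}\Big)^{N'}\big\|E\tau^{N'}\p^IF(s')\big\|_{L^\infty}ds'.
\]
Since $\tau'=-d\tau$ and $e^{-\delta|s|}\le d/\delta$, we have
\[
\int_{-\infty}^s\Big(\frac{\tau(s)}{\tau(s')}\Big)^{N'}e^{-\delta|s'|}\,ds'\lesssim\frac1{N'+1}.
\]
Using also $\tau^{N'}\lesssim e^{\delta|s|}\tau^N$, we find
\[
\frac1{N'!}\big\|E\tau^{N'}\p^I\zeta\big\|_{L^\infty}\lesssim(N+1)[\zeta_1]_{N,\infty,\beta+\delta}+[F]_{N,\infty,\beta+2\delta}.
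\]
Together with Lemma \ref{l:calculus}(b), this bounds $\zeta$, $\zeta_s$, and $\n\zeta$. The equation then bounds $m\zeta_x$. This proves (a) and the $L^\infty$ part of (b).

For the $L^2$ part of (b), take the weight $W_N$ with $\beta=\mu/2$. Multiply the equation for $\p^I\zeta$ by $W_N^2w\,\p^I\zeta$, integrate over $x>b'$, and let $b'\downarrow b$. The flux at $x=b'$ has a favorable sign. The identity $(wm)'=3w$ produces the damping coefficient $\frac32-W_N'/W_N\ge\Gamma_N$. Hence
\[
\|\Gamma_N^{1/2}W_N\p^I\zeta\|_{L^2}\lesssim\|\Gamma_N^{-1/2}W_N\p^IF\|_{L^2}+\|W_N\p^I\zeta_1\|_{L^2}\lesssim\frac{\|F\|_\mu+|\zeta_1|_\mu}{(N+1)^6}.
\]
As in \eqref{e:EtoE}, this bounds $\|(\zeta,\zeta_s,\n\zeta)\|_{2,\mu/2}$, and the equation again bounds $m\zeta_x$. \qed

\begin{thebibliography}{99}

\bibitem{Alinhac} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations \textbf{14} (1989).

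\bibitem{BS} S. Benzoni-Gavage and D. Serre, \emph{Multidimensional Hyperbolic Partial Differential Equations}, Oxford University Press, 2007.

\bibitem{Chemin} J.-Y. Chemin, \emph{Le syst\`eme de Navier--Stokes incompressible soixante dix ans apr\`es Jean Leray}, S\'emin. Congr. \textbf{9}, Soc. Math. France, 2004.

\bibitem{CCWW} G.-Q. Chen, S. Chen, D. Wang, and Z. Wang, \emph{A multidimensional piston problem for the Euler equations for compressible flow}, Discrete Contin. Dyn. Syst. \textbf{13} (2005).

\bibitem{Chen} S. Chen, \emph{A singular multi-dimensional piston problem in compressible flow}, J. Differential Equations \textbf{189} (2003).

\bibitem{CWZ} S. Chen, Z. Wang, and Y. Zhang, \emph{Global existence of shock front solutions to the axially symmetric piston problem for compressible fluids}, J. Hyperbolic Differ. Equ. \textbf{1} (2004).

\bibitem{Cialdea} G. Cialdea, \emph{Nonlinear stability of the Guderley imploding shock wave in radial symmetry}, arXiv:2610.01690.

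\bibitem{CF} R. Courant and K. O. Friedrichs, \emph{Supersonic Flow and Shock Waves}, Interscience, 1948.

\bibitem{GR} D. Ginsberg and I. Rodnianski, \emph{The stability of irrotational shocks and the Landau law of decay}, arXiv:2403.13568.

\bibitem{Goldstein} M. E. Goldstein, \emph{Unsteady vortical and entropic distortions of potential flows round arbitrary obstacles}, J. Fluid Mech. \textbf{89} (1978).

\bibitem{HJ} M. Had\v zi\'c and J. Jang, \emph{Nonlinear stability of expanding star solutions of the radially symmetric mass-critical Euler--Poisson system}, Comm. Pure Appl. Math. \textbf{71} (2018).

\bibitem{JL} J. Jang and T. M. Leslie, \emph{Stability of self-similar expansions for self-gravitating hyperelastic bodies}, arXiv:2611.19102.

\bibitem{LWY} J. Li, I. Witt, and H. Yin, \emph{Global multidimensional shock waves of 2-dimensional and 3-dimensional unsteady potential flow equations}, SIAM J. Math. Anal. \textbf{50} (2018).

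\bibitem{Majda1} A. Majda, \emph{The stability of multidimensional shock fronts}, Mem. Amer. Math. Soc. \textbf{41} (1983), no. 275.

\bibitem{Majda2} A. Majda, \emph{The existence of multidimensional shock fronts}, Mem. Amer. Math. Soc. \textbf{43} (1983), no. 281.

\bibitem{Metivier} G. M\'etivier, \emph{Stability of multidimensional shocks}, in Advances in the Theory of Shock Waves, Birkh\"auser, 2001.

\bibitem{Morfey} C. L. Morfey, \emph{Acoustic energy in non-uniform flows}, J. Sound Vibration \textbf{14} (1971).

\bibitem{Nishida} T. Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. \textbf{12} (1977).

\bibitem{Taylor} G. I. Taylor, \emph{The air wave surrounding an expanding sphere}, Proc. Roy. Soc. London Ser. A \textbf{186} (1946).

\bibitem{ZYZ} P. Zhou, H. Yu, and X. Zhang, \emph{Shock solutions of a 3D spherical piston problem for the compressible Euler equations}, arXiv:2611.08260.

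\bibitem{Viscous} \emph{Viscous asymptotic profiles and global dynamics of piston-driven spherical shocks}, arXiv:2612.10397.

\end{thebibliography}
\end{document}
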